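# Ornstein's non-inequality for every homogeneity, and its sharp exponent for mixed derivatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the anisotropic Ornstein conjecture of Kazaniecki, Stolyarov and Wojciechowski: an $L^1$ estimate between differential operators of the same weighted degree holds only in the case of linear dependence. The proof covers systems with measurable coefficients on every homogeneous Lie group. We also settle a quantitative conjecture of Kazaniecki and Wojciechowski. On trigonometric polynomials of degree $N$, the best constant in $\|f_{xy}\|_1\le K(\|f_{xx}\|_1+\|f_{yy}\|_1)$ has exact order $\log N/\log\log N$. For $\partial_x^a\partial_y^b$, the conjectured exponent $1$ of $\log N$ is correct if and only if $a$ and $b$ are both odd.

## 1. Introduction

### Previous results

Ornstein [O] proved the following for homogeneous constant-coefficient operators of the same order. If

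$$\|Qf\|_1\le C\sum_j\|P_jf\|_1\qquad\text{for all }f\in C_c^\infty(\mathbb R^d),\tag{1}$$

then $Q$ is a linear combination of the $P_j$. Conti, Faraco and Maggi [CFM] connected this with rank-one convexity. Kirchheim and Kristensen [KK] extended it to systems with locally integrable coefficients.

Kazaniecki, Stolyarov and Wojciechowski [KSW, Conjecture 1] conjectured the same conclusion when all monomials $\partial^\alpha$ in the operators satisfy $\sum\gamma_j\alpha_j=1$, for arbitrary fixed weights $\gamma_j>0$. They proved it when all the orders $|\alpha|$ have the same parity. Kazaniecki and Wojciechowski [KW] replaced parity by other geometric conditions, in the case where each operator is a single monomial. To my knowledge these are the strongest previous results. They do not decide, for example, whether $\partial_1^4\partial_2^2$ is controlled by $\partial_1^8,\ \partial_1^6\partial_2,\ \partial_1^2\partial_2^3,\ \partial_2^4$.

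The paper [KW] also studies the best constant on trigonometric polynomials of degree $N$. It proves lower bounds $(\log N)^\phi$ with $\phi\le1/2$ and notes the upper bound $\log N$. It conjectures that the optimal exponent in its theorems is $\phi=1$. The same construction was recently transferred to quantum tori in [TW].

### New results

Let $G$ be a *homogeneous group* [FS]. This is a simply connected nilpotent Lie group, identified with $\mathbb R^d$ by exponential coordinates for a basis $X_1,\dots,X_d$ of left-invariant vector fields, on which the maps

$$\delta_r(x)=(r^{\gamma_1}x_1,\dots,r^{\gamma_d}x_d),\qquad \gamma_j>0,$$

are automorphisms. Examples are $(\mathbb R^d,+)$ with any positive weights, and all Carnot groups. Put $X^\alpha=X_1^{\alpha_1}\cdots X_d^{\alpha_d}$ and $[\alpha]=\sum\gamma_j\alpha_j$. Fix $k>0$. Vectors carry Euclidean norms.

**Theorem 1.** Let $V,E$ be finite-dimensional real spaces. Let $L=\sum_{[\alpha]=k}C_\alpha X^\alpha$, where the ranges of the linear maps $C_\alpha:V\to E$ together span $E$. Let $F:E\to\mathbb R$ be Lipschitz and positively $1$-homogeneous. Then

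$$\int_GF(Lu)\ge0\qquad\text{for all }u\in C_c^\infty(G;V)\tag{2}$$

if and only if $F\ge\ell$ for some linear functional $\ell$.

**Theorem 2.** Let $\Omega\subset G$ be open. Let $P=\sum_{[\alpha]\le k}P_\alpha(x)X^\alpha$ and $Q=\sum_{[\alpha]\le k}Q_\alpha(x)X^\alpha$ have real or complex matrix coefficients in $L^1_{\rm loc}(\Omega)$. Suppose that

$$\|Qu\|_1\le C\|Pu\|_1+C'\sum_{[\alpha]<k}\|X^\alpha u\|_1$$

for all vector-valued $u\in C_c^\infty(\Omega)$. Then there is a measurable matrix function $T$, with operator norm at most $C$, such that $Q_\alpha=TP_\alpha$ almost everywhere whenever $[\alpha]=k$.

For $G=\mathbb R^d$ and constant coefficients, this is the full conjecture of [KSW]. On the Heisenberg group it shows, for instance, that $[X,Y]u$ is not controlled in $L^1$ by $X^2u$, $Y^2u$ and $(XY+YX)u$.

Theorem 2 also classifies all $L^1$ estimates between monomials on a cube, with no homogeneity assumption. Boman [B] solved the corresponding problem in the supremum norm. The new part below is necessity.

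**Theorem 3.** Let $A\subset\mathbb Z_+^d$ be finite and let $\beta\in\mathbb Z_+^d$. An estimate

$$\|\partial^\beta f\|_1\le C\sum_{\alpha\in A}\|\partial^\alpha f\|_1,\qquad f\in C_c^\infty((0,1)^d),$$

holds if and only if there are a possibly empty set $J\subset\{1,\dots,d\}$ and a point

$$y\in\operatorname{conv}\{\alpha\in A:\ \alpha_i=\beta_i\text{ for all }i\notin J\}$$

with $y_j>\beta_j$ for all $j\in J$.

For the quantitative problem, fix integers $a\ge b\ge1$ and put $l=a+b$. Let $K_N$ be the best constant in

$$\|\partial_1^a\partial_2^bf\|_{L^1(\mathbb T^2)}\le K_N\big(\|\partial_1^lf\|_{L^1(\mathbb T^2)}+\|\partial_2^lf\|_{L^1(\mathbb T^2)}\big)$$

for trigonometric polynomials of degree at most $N$ in each variable.

**Theorem 4.** For large $N$, with constants depending only on $a,b$:

1. If $a$ and $b$ are both odd, then $K_N\asymp\dfrac{\log N}{\log\log N}$.
2. Otherwise,
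$$\Big(\frac{\log N}{\log\log N}\Big)^{a/l}\lesssim K_N\lesssim(\log N)^{a/l}(\log\log N)^2.$$

The previous lower exponents were $1/2$ in case 1 and $a/(2l)$ in case 2 [KW, Theorems 4 and 2]. So the conjectured exponent $1$ is correct in case 1, although the order $\log N$ is not attained. The conjecture is false in case 2: for $\partial_1^2\partial_2$ the exponent is $2/3$. We do not determine the exact power of $\log\log N$ in case 2.

### The method

Limanskii and Malamud [LM, §4.4] exploit the fact that *an operator has more than one principal part*. They prove isotropic $L^\infty$ theorems by choosing new weights and passing to an anisotropic principal part.

We use their idea in the opposite direction, and repeatedly. The given weights serve to build a quasiconvex envelope, as in [KSW]. The *isotropic* principal part of the same operator then gives one direction in which this envelope is convex. A tangent-cone argument, as in [KK], removes that direction. The quotient operator has its own isotropic principal part, which gives the next direction. Unlike [KK] and [KSW], we never need a spanning set of convex directions.

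The route proposed in [KSW, Conjecture 2] was to show that every Lipschitz, $1$-homogeneous, separately subharmonic function on $(\mathbb R^2)^n$ is nonnegative. That statement is false. For $z,w\in\mathbb R^2$ put

$$\varrho=(|z|^2+|w|^2)^{1/2},\qquad F(z,w)=3|z+w|-\varrho .$$

Both partial Laplacians of $F$ are at least $3/|z+w|-2/\varrho\ge0$ in the sense of distributions. Yet $F(z,-z)<0$ for $z\neq0$.

## 2. Proof of Theorem 1

We use these standard facts [FS]. Lebesgue measure is bi-invariant on $G$, and $X_j=\partial_j$ at the origin. For test functions $\varphi$ one has $\int X_j\varphi=0$ and $X^\alpha(\varphi\circ\delta_r)=r^{[\alpha]}(X^\alpha\varphi)\circ\delta_r$.

In particular $\int Lu=0$, so $F\ge\ell$ implies (2).

For the converse, call a nonempty bounded open set with null boundary a *domain*. Write $\langle\cdot\rangle_U$ for the average over $U$.

**Lemma 5.** Let $U,W$ be domains and $\varepsilon>0$. There are finitely many disjoint sets $g_i\delta_{r_i}(U)\subset W$ that cover $W$ up to measure $\varepsilon$.

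*Proof.* Choose a compact $K\subset W$ with $|K|\ge|W|/2$, and then $r$ so small that $K\delta_r(U)\subset W$. Take a maximal disjoint family of sets $g_i\delta_r(U)$ with $g_i\in K$. It is finite. By maximality, the sets $g_i\delta_r(UU^{-1})$ cover $K$. Hence the family covers at least the fraction $|U|/(2|UU^{-1}|)$ of $W$. Remove the closures of its members and repeat on the remaining domain, if it is nonempty. ∎

Assume (2). We induct on $\dim E$, the case $E=0$ being trivial.

### Step 1. The envelope

Define

$$B(z)=\inf\{\langle F(z+Lu)\rangle_U:\ U\text{ a domain},\ u\in C_c^\infty(U;V)\}.$$

Then $B\le F$, and $B(0)=0$ by (2). The functions under the infimum share the Lipschitz constant of $F$, so $B$ is finite and Lipschitz. It is also positively $1$-homogeneous. We claim that

$$B(z)\le\langle B(z+Lv)\rangle_W\tag{3}$$

for every domain $W$ and every $v\in C_c^\infty(W;V)$.

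Split $W$, up to a null set, into finitely many domains $W_j$ on which $z+Lv$ is within $\varepsilon$ of a constant $z_j$. Choose $U_j$ and $u_j$ with $\langle F(z_j+Lu_j)\rangle_{U_j}\le B(z_j)+\varepsilon$.

Pack $W_j$ with sets $g\delta_r(U_j)$ by Lemma 5. On each of them place the function $x\mapsto r^ku_j(\delta_{1/r}(g^{-1}x))$. Its image under $L$ is $(Lu_j)(\delta_{1/r}(g^{-1}x))$. If the uncovered measure is small enough, the sum $w$ of all these functions satisfies

$$\langle F(z_j+Lw)\rangle_{W_j}\le B(z_j)+2\varepsilon\quad\text{for every }j.$$

Therefore

$$B(z)\le\langle F(z+Lv+Lw)\rangle_W\le\langle B(z+Lv)\rangle_W+O(\varepsilon),$$

which proves (3).

### Step 2. A second principal part gives a convex direction

Let $m$ be the largest *ordinary* order $|\alpha|$ with $C_\alpha\ne0$. Since $k>0$, we have $m\ge1$. Choose $\xi\in\mathbb R^d\setminus\{0\}$ and $v_0\in V$ such that

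$$e:=\sum_{|\alpha|=m}\xi^\alpha C_\alpha v_0\ne0.$$

Put $\varphi(x)=\xi\cdot x$ and

$$e(x)=\sum_{|\alpha|=m}\prod_j(X_j\varphi(x))^{\alpha_j}\,C_\alpha v_0 .$$

This function is continuous, and $e(0)=e$.

Let $g$ be smooth and $1$-periodic with mean zero, and let $h$ be periodic with $h^{(m)}=g$. For a ball $W$ centred at $0$ and $\chi\in C_c^\infty(W)$, put $v_\lambda=\lambda^{-m}\chi\,h(\lambda\varphi)v_0$. Leibniz's rule gives, uniformly in $x$,

$$Lv_\lambda(x)=\chi(x)\,g(\lambda\,\xi\cdot x)\,e(x)+O(1/\lambda).$$

Insert this in (3) and let $\lambda\to\infty$. Periodic averaging yields

$$B(z)\le\Big\langle\int_0^1B\big(z+\chi(x)g(\theta)e(x)\big)\,d\theta\Big\rangle_W .$$

Let $\chi$ increase to $1$ on $W$, and then shrink $W$ to the origin. Finally, let $g$ converge boundedly to a function equal to $t$ and $-t$ on the two halves of the period. We obtain

$$B(z)\le\tfrac12B(z+te)+\tfrac12B(z-te).$$

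Since $B$ is continuous, it is convex on every line parallel to $e$.

### Step 3. Removing that direction

The function $t\mapsto B(z+te)-tB(e)$ is convex. For $t\ge0$ it equals $B(z+te)-B(te)$, which is bounded. Hence it is nonincreasing, and

$$H(z):=\lim_{t\to\infty}\big(B(z+te)-B(te)\big)\le B(z).$$

The function $H$ is Lipschitz and positively $1$-homogeneous. It satisfies $H(z+se)=H(z)+sB(e)$ for all $s\in\mathbb R$. Applying (3) at the point $te$ and using dominated convergence gives $\int H(Lv)\ge0$ for every test function $v$.

Choose a linear functional $\ell_0$ with $\ell_0(e)=B(e)$, and let $\pi:E\to E/\mathbb Re$ be the quotient map. Then $H-\ell_0=F'\circ\pi$ for a Lipschitz, positively $1$-homogeneous function $F'$. Since $\int Lv=0$, the pair $(\pi L,F')$ satisfies (2). The ranges of the maps $\pi C_\alpha$ span the quotient.

By induction, $F'\ge\ell'$ for a linear functional $\ell'$. Thus

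$$F\ge B\ge H\ge\ell_0+\ell'\circ\pi .\qquad∎$$

## 3. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** By the differentiation theorem on homogeneous groups [FS], almost every $x\in\Omega$ satisfies

$$\int_K|c(x\delta_ry)-c(x)|\,dy\to0\qquad(r\to0)$$

for all compact $K$ and every coefficient $c$ of $P$ and $Q$. Fix such an $x$.

Given $u\in C_c^\infty(G)$, define $u_r(x\delta_ry)=r^ku(y)$. Apply the hypothesis to $u_r$, change variables, and let $r\to0$. Terms with $[\alpha]<k$ carry a factor $r^{k-[\alpha]}$ and disappear. What remains is (2) for

$$Lu=(X^\alpha u)_{[\alpha]=k},\qquad F(z)=C|\mathbf P(x)z|-|\mathbf Q(x)z|,$$

where $\mathbf P(x)z=\sum_{[\alpha]=k}P_\alpha(x)z_\alpha$ and $\mathbf Q$ is defined likewise. Complex spaces are regarded here as real spaces.

Theorem 1 gives $F\ge\ell$. Since $F$ is even, $F\ge|\ell|\ge0$. Thus $|\mathbf Q(x)z|\le C|\mathbf P(x)z|$ for all $z$. The matrix $T(x)=\mathbf Q(x)\mathbf P(x)^+$, where $^+$ is the Moore–Penrose inverse, is measurable in $x$. It satisfies $\|T\|\le C$ and $\mathbf Q=T\mathbf P$. ∎

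**Proof of Theorem 3.** *Necessity.* Clearly $A\neq\emptyset$. We induct on $d$, starting from the trivial case $d=0$.

Suppose that the condition fails for $J=\{1,\dots,d\}$. Then $\operatorname{conv}A$ misses the open orthant $\beta+(0,\infty)^d$. Separation gives a nonzero $w\in[0,\infty)^d$ with $w\cdot\alpha\le w\cdot\beta$ for all $\alpha\in A$.

Write $x=(x',x'')$, where $x'$ consists of the coordinates with $w_j>0$. Test the estimate on $f=g(x')h(x'')$. For fixed $h$, this is an estimate for $g$ with constant coefficients $\|\partial^{\beta''}h\|_1$ and $\|\partial^{\alpha''}h\|_1$.

If $w\cdot\beta>0$, apply Theorem 2 with the weights $w_j$ and $k=w\cdot\beta$. Comparing the coefficients of $\partial^{\beta'}$ gives

$$\|\partial^{\beta''}h\|_1\le C|A|\sum_{\alpha\in A:\ \alpha'=\beta'}\|\partial^{\alpha''}h\|_1 .$$

If $w\cdot\beta=0$, then $\alpha'=\beta'=0$ for all $\alpha\in A$, and the same inequality is immediate.

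The constant does not depend on $h$. So the induction hypothesis, in the variables $x''$, gives a set $J$ and a point $y''$. The same $J$ and the point $y=(\beta',y'')$ satisfy the condition.

*Sufficiency.* If $J=\emptyset$, then $\beta\in A$. Otherwise, Fubini's theorem reduces the claim to $J=\{1,\dots,d\}$.

Let $\Delta_s$, $s\in\mathbb Z_+^d$, be the smooth inhomogeneous product Littlewood–Paley projections. Let $\alpha^s$ be obtained from $\alpha$ by setting to zero the coordinates with $s_j=0$. The Bernstein inequalities and the one-dimensional Poincaré inequality give

$$2^{s\cdot\alpha}\|\Delta_sf\|_1\lesssim\|\partial^{\alpha^s}f\|_1\le\|\partial^\alpha f\|_1 .$$

Since $s\cdot y\le\max_{\alpha\in A}s\cdot\alpha$, it follows that

$$\|\partial^\beta\Delta_sf\|_1\lesssim2^{-s\cdot(y-\beta)}\sum_{\alpha\in A}\|\partial^\alpha f\|_1 .$$

This is summable in $s$. ∎

## 4. Theorem 4: lower bounds

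Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, with normalized measure. We use products of Riesz type, as in [KW]. The improvement is that consecutive frequencies need only a polynomial ratio.

Fix a large integer $n$. Put $(y,y')=(1,-1)$ in case 1, and $(y,y')=(0,n^{-1/l})$ in case 2. Fix a smooth $h\ge0$ on $\mathbb T$ that has mean $1$ and vanishes on $[0,\pi]$.

**A martingale model.** Let $\theta_1,\dots,\theta_n$ be independent and uniform on $\mathbb T$. Put $Z_k=\prod_{j\le k}h(\theta_j)$, with $Z_0=1$. For $y_1,\dots,y_n\in\{y,y'\}$ define

$$W_c=\sum_{k=1}^ny_k^c\,(Z_k-Z_{k-1}),\qquad c\in\{0,b,l\},$$

with the convention $0^0=1$.

The sum $W_0$ telescopes. So does $W_l$ in case 1, while in case 2 we have $0\le y_k^l\le1/n$. Hence $\mathbb E|W_0|\le2$ and $\mathbb E|W_l|\le2$.

The events $\{Z_{k-1}>0=h(\theta_k)\}$ are disjoint, so

$$\mathbb E\max_k|Z_k-Z_{k-1}|\ge\sum_k\mathbb E\big(Z_{k-1}\mathbf 1_{\{h(\theta_k)=0\}}\big)\ge n/2 .$$

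For fixed $\theta$, the average of $|W_b|$ over all choices of $(y_k)$ is at least $\frac12|y^b-y'^b|\max_k|Z_k-Z_{k-1}|$. We can therefore fix a choice with

$$\mathbb E|W_b|\ge\tfrac n4\,|y^b-y'^b| .\tag{4}$$

**Transfer to the torus.** Let $H$ be periodic with $H^{(l)}=h-1$. Put

$$\Lambda=n^2,\qquad q_k=(\Lambda^k,\lfloor\Lambda^ky_k\rfloor),\qquad \Pi_k(x)=\prod_{j\le k}h(q_j\cdot x),$$

$$f(x)=\sum_{k=1}^n\Lambda^{-kl}\,\Pi_{k-1}(x)\,H(q_k\cdot x).$$

Take independent uniform variables $X'\in\mathbb T^2$ and $t_1,\dots,t_n\in[0,2\pi]$. Set

$$X=X'+\Big(\sum_it_i\Lambda^{-i},\,0\Big),\qquad\theta_k=q_k\cdot X'+\sum_{i\le k}t_i\Lambda^{k-i}\pmod{2\pi}.$$

Then $X$ is uniform on $\mathbb T^2$. Each $\theta_k$ is uniform given $X',t_1,\dots,t_{k-1}$, so the $\theta_k$ are independent and uniform. Moreover $q_k\cdot X=\theta_k+O(1/\Lambda)$. Comparing the products factor by factor gives

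$$\mathbb E|\Pi_k(X)-Z_k|\le(1+C/\Lambda)^k-1\lesssim1/n .$$

For $r\le l+1$, each term of an $r$-th derivative of $\Pi_k$ has at most $r$ differentiated factors. The same comparison therefore gives

$$\|\nabla^r\Pi_k\|_1\lesssim(1+C/\Lambda)^k\Big(\sum_{j\le k}|q_j|\Big)^r\lesssim\Lambda^{kr}.$$

Apply $\partial_1^{l-c}\partial_2^c$ to the $k$-th summand of $f$. By Leibniz's rule, the result is $y_k^c(\Pi_k-\Pi_{k-1})$ up to an error $O(1/\Lambda)$ in $L^1$. Consequently

$$\mathbb E\big|\partial_1^{l-c}\partial_2^cf(X)-W_c\big|\lesssim1,\qquad\|\nabla^{l+1}f\|_1\lesssim\Lambda^n=n^{2n}.\tag{5}$$

**Truncation.** For the rest of the paper, fix a smooth radial function $\chi$ that equals $1$ for $|\xi|\le1/2$ and $0$ for $|\xi|\ge1$. Write $S_r=\chi(rD)$.

Given $N$, take the largest $n$ with $n^{2n}\le N$. Then $n\asymp\log N/\log\log N$. The polynomial $S_{1/N}f$ has degree at most $N$, and

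$$\|\nabla^l(S_{1/N}f-f)\|_1\lesssim N^{-1}\|\nabla^{l+1}f\|_1\lesssim1 .$$

By (4) and (5), $K_N\gtrsim n|y^b-y'^b|$ for large $N$. This quantity is $2n$ in case 1 and $n^{a/l}$ in case 2. ∎

## 5. Theorem 4: upper bounds

We may assume that $f$ is real. Put

$$u=(\partial_1^lf,\partial_2^lf),\qquad v=\partial_1^a\partial_2^bf,\qquad P(\xi)=(\xi_1^l,\xi_2^l),$$

and normalize $\|u\|_1=1$. Then $v=m(D)\cdot u$, where

$$m(\xi)=\xi_1^a\xi_2^b\,P(\xi)/|P(\xi)|^2$$

is even, homogeneous of degree $0$, and smooth away from $0$. Both $u$ and $v$ are annihilated by $S_1$, and fixed by $S_r$ for $r\le1/(4N)$. Put $\psi_0(\xi)=\chi(\xi)-\chi(2\xi)$.

Smoothing by a positive kernel decreases $\|u\|_1$, and the total decrease is at most $1$. So at most scales $u$ points locally in almost one direction. This principle is used for Sobolev-type embeddings in [ASW] and [S]. Here it gives an approximate differential equation for $f$ at those scales.

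### 5.1. Local estimates

Let $p_t(x)=\frac t{2\pi}(t^2+|x|^2)^{-3/2}$ be the Poisson kernel on $\mathbb R^2$. For periodic $g$ write $g_t=p_t*g$. For a given $\tau>0$, define the function

$$[g]=p_\tau*|g|,\qquad\text{so that}\quad\int_{\mathbb T^2}[g]=\|g\|_1 .$$

For a multiplier $\sigma=\hat\mu$, let $\|\sigma\|_\tau$ be the least $c$ such that $|\mu|*p_\tau\le c\,p_\tau$. This quantity is subadditive and submultiplicative, and

$$[\sigma(D)g]\le\|\sigma\|_\tau[g]\quad\text{pointwise.}$$

Vector multipliers are treated componentwise.

**Lemma 6.**

(a) Let $q\in\{1,2\}$, let $\varphi$ be smooth and supported in $[-2,2]^q$, and let $T:\mathbb R^2\to\mathbb R^q$ be linear with $\|T\|\le4\tau$. Then $\|\varphi\circ T\|_\tau\lesssim\|\varphi\|_{C^6}$.

(b) If $s\le\tau$ and $s/2\le r\le2s$, then $[S_rg]\lesssim[g_s]$.

(c) For continuous $z:\mathbb T^2\to\mathbb R^2$, put $\mathcal D(z)=[z]-|z_\tau|\ge0$. Then $\int\mathcal D(z)=\|z\|_1-\|z_\tau\|_1$. For each $x$ there is a constant unit vector $e$ such that

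$$[e^\perp\cdot z](x)\le\big(2\,\mathcal D(z)(x)\,[z](x)\big)^{1/2}.$$

*Proof.* (a) We have $p_\tau(x-y)\le(1+|y|/\tau)^3p_\tau(x)$. Hence $\|\hat\mu\|_\tau\le\int(1+|y|/\tau)^3\,d|\mu|(y)$. The kernel of $\varphi$ is bounded by $C\|\varphi\|_{C^6}(1+|y|)^{-6}$. The measure corresponding to $\varphi\circ T$ is the image of that kernel under the transpose of $T$.

(b) Write

$$\chi(r\xi)e^{s|\xi|}=2\chi(r\xi)\cosh(s|\xi|)-\chi(r\xi)e^{-s|\xi|}.$$

The first term is smooth, so (a) applies. For the second, use (a) and $p_s*p_\tau=p_{s+\tau}\le2p_\tau$.

(c) Choose $e$ with $e\cdot z_\tau(x)=|z_\tau(x)|$. Then $\mathcal D(z)(x)=[\,|z|-e\cdot z\,](x)$. Now use $|e^\perp\cdot z|^2\le2|z|(|z|-e\cdot z)$ and the Cauchy–Schwarz inequality. ∎

### 5.2. The bound $K_N\lesssim\log N/\log\log N$

This bound holds for all $a,b$. Let $R=2^I$ with $I\ge1$. For $r>0$ put

$$s=r/R,\qquad\tau=r-s,\qquad\psi(\xi)=\chi(s\xi)-\chi(r\xi).$$

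Note that $s\le\tau$ and $r\le2\tau$.

**Lemma 7.** There is $C_0=C_0(l)\ge1$ such that, uniformly in $r$, $R$ and unit vectors $e$,

$$[\psi(D)v]\lesssim[u_s]+R^{C_0}[e^\perp\cdot u_s].$$

*Proof.* Write $\sigma(\xi)=e^\perp\cdot P(\xi)=c_1\xi_1^l+c_2\xi_2^l$. If $|c_2|\ge|c_1|$, factor $\sigma=c_2\prod_j(\xi_2-\lambda_j\xi_1)$ over $\mathbb C$, and bound each factor below by the modulus of its real part. The other case is symmetric. We obtain real unit vectors $\nu_1,\dots,\nu_l$ with

$$|\sigma(\xi)|\ge2^{-1/2}\prod_j|\nu_j\cdot\xi| .$$

Fix $\eta\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and put $\zeta(\xi)=\prod_j(1-\eta(r\nu_j\cdot\xi))$. Since $\psi(D)=\psi(D)S_{s/2}$,

$$\psi(D)v=\big(\psi(1-\zeta)m\big)(D)\cdot S_{s/2}u+\Big(\frac{\psi\,\zeta\,\xi_1^a\xi_2^b}{\sigma}\Big)(D)\,S_{s/2}(e^\perp\cdot u).$$

By Lemma 6(b), it suffices to bound the norms of these two multipliers by $O(1)$ and $O(R^{C_0})$.

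The second multiplier has the form $\varphi(s\xi)$, with $\varphi$ supported in the unit disc. On that support $|\sigma|\gtrsim R^{-l}$, and each derivative of a cutoff costs $O(R)$. So $\|\varphi\|_{C^6}\lesssim R^{C_0}$, and Lemma 6(a) applies.

For the first multiplier, expand $1-\zeta$. Each term contains a factor $\eta(r\nu_j\cdot\xi)$, and all such factors have bounded norm. It therefore suffices to prove, for every unit vector $\nu$, that

$$\|\psi(\xi)\,m(\xi)\,\eta(r\nu\cdot\xi)\|_\tau\lesssim1 .\tag{6}$$

Rotate coordinates so that $\nu=(0,1)$. Since $m$ is even, it takes a single value $m_0$ on the punctured axis $\xi_2=0$. The multiplier $m_0\psi(\xi)\eta(r\xi_2)$ has bounded norm by Lemma 6(a).

The function $\Psi=\psi_0\cdot(m-m_0)$ is smooth, with bounds uniform in $\nu$, and vanishes on the axis. Since $\psi(\xi)=\sum_{i=1}^I\psi_0(2^{-i}r\xi)$,

$$\psi(\xi)(m(\xi)-m_0)\eta(r\xi_2)=\sum_{i=1}^I\varphi_i(2^{-i}r\xi_1,\,r\xi_2),\qquad\varphi_i(\xi)=\Psi(\xi_1,2^{-i}\xi_2)\,\eta(\xi_2).$$

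The vanishing of $\Psi$ on the axis gives $\|\varphi_i\|_{C^6}\lesssim2^{-i}$. Lemma 6(a) now proves (6). ∎

At each point choose $e$ by Lemma 6(c), applied to $z=u_s$. Integrating Lemma 7 and using Cauchy–Schwarz gives

$$\|(S_s-S_r)v\|_1\lesssim1+R^{C_0}\big(\|u_s\|_1-\|u_r\|_1\big)^{1/2}.$$

Sum over $r=R^{-j}$, $0\le j<J$, where $J=\lceil\log(4N)/\log R\rceil$. The differences of norms telescope, so

$$\|v\|_1\lesssim J+R^{C_0}J^{1/2}.$$

Choosing $R\asymp(\log N)^{1/(4C_0)}$ gives $K_N\lesssim\log N/\log\log N$. This completes case 1.

### 5.3. The upper bound in case 2

Put $\kappa=a/l\ge1/2$. Define

$$\Phi(z)=\operatorname{sgn}(z_\iota)\,|z_1|^{a/l}|z_2|^{b/l},$$

where $\iota=2$ if $b$ is odd and $\iota=1$ otherwise. Since $a$ and $b$ are not both odd,

$$\Phi(P(\xi))=\xi_1^a\xi_2^b .$$

Also $|\Phi(z)|\le|z|$, and $\Phi(tz)=t\Phi(z)$ for all real $t$. We compare $v$ with $\Phi(u)$ one scale at a time.

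Let $n$ be the least power of $2$ with $n\ge\log_2(4N)$. For $s=2^{-j}$, $1\le j\le n$, put $\tau=(n-1)s$ and

$$E_s=(S_s-S_{2s})v-\Phi(S_su)+\Phi(S_{2s}u).$$

Then

$$v-\Phi(u)=\sum_sE_s .\tag{7}$$

Let $\mathcal A$ consist of the matrices $\operatorname{diag}(Y,1)$ and $\operatorname{diag}(1,Y)$ with $Y\in\{1,\frac12,\frac14,\dots,\frac1n\}$. For $A=\operatorname{diag}(A_1,A_2)\in\mathcal A$ put $\rho=A_1^{a/l}A_2^{b/l}$. Then $\rho\ge Y^\kappa$ and $\Phi(Az)=\rho\,\Phi(z)$.

**Lemma 8.** For every $A\in\mathcal A$,

$$\rho\,[E_s]\lesssim(\log n)\,[Au_s].\tag{8}$$

If $e$ is a unit vector with $|e_1|,|e_2|\ge1/6$, then also

$$\rho\,[E_s]\lesssim(\log n)\,[e^\perp\cdot Au_s].\tag{9}$$

*Proof.* Put $\xi'=A^{1/l}\xi$. The maps $f\mapsto Au$ and $f\mapsto\rho v$ have symbols $i^lP(\xi')$ and $i^l\Phi(P(\xi'))$.

Let $M$ be homogeneous of degree $0$ and smooth away from $0$. On the support of $\psi_0(s\xi)$ we have $1/(4ns)\le|\xi'|\le1/s$. Hence

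$$\psi_0(s\xi)M(\xi')=\psi_0(s\xi)\sum_{p=-1}^{\log_2(2n)}(\psi_0M)(2^ps\xi').$$

Since $2ns\le4\tau$, Lemma 6(a) gives

$$\|\psi_0(s\xi)M(\xi')\|_\tau\lesssim(\log n)\,\|\psi_0M\|_{C^6}.\tag{10}$$

Take $M=m$, and recall that $S_s-S_{2s}=\psi_0(sD)S_{s/2}$. Then (10) and Lemma 6(b) bound the linear term of $\rho E_s$. The other two terms are bounded by Lemma 6(b) and $\rho|\Phi(z)|\le|Az|$. This proves (8).

For (9), put $\Phi_e(z)=\Phi(z)-\Phi(e)\,e\cdot z$. This function is $1$-homogeneous and vanishes on $\mathbb Re$. It is smooth near $\pm e$, uniformly for the permitted $e$. Hence

$$|\Phi_e(z)|\lesssim|e^\perp\cdot z| .\tag{11}$$

Consider

$$M_e(\xi)=\frac{\Phi_e(P(\xi))}{e^\perp\cdot P(\xi)} .$$

The numerator and denominator are polynomials in $\xi$ whose coefficients are smooth in $e$ when $e_1e_2\neq0$. The denominator has nonzero $\xi$-gradient for $\xi\neq0$, and the numerator vanishes wherever the denominator does. By Hadamard's lemma, $M_e(\xi)$ is jointly smooth in $e$ and $\xi\ne0$. By compactness, $\|\psi_0M_e\|_{C^6}\lesssim1$ for the permitted $e$.

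Finally,

$$\rho E_s=\big(\psi_0(s\xi)M_e(\xi')\big)(D)\,S_{s/2}(e^\perp\cdot Au)-\Phi_e(S_sAu)+\Phi_e(S_{2s}Au).$$

So (9) follows from (10), (11) and Lemma 6(b). ∎

We claim that, pointwise,

$$[E_s]\lesssim(\log n)\Big(n^{\kappa-1}[u_s]+n^{\kappa-1/2}\Big([u_s]\sum_{A\in\mathcal A}\mathcal D(Au_s)\Big)^{1/2}\Big).\tag{12}$$

Fix $x$, and evaluate all brackets at $x$. Let $w_+\ge w_-$ be the brackets of the two components of $u_s$. We choose $A\in\mathcal A$ with the entry $Y$ acting on the component whose bracket is $w_+$.

If $w_-\le w_+/n$, take $Y=1/n$. Then $[Au_s]\le2[u_s]/n$, and (8) gives (12).

Otherwise, choose $Y$ with $Y\le w_-/w_+\le2Y$, and put $z=Au_s$. Then

$$[z]\le3[z_i]\quad(i=1,2),\qquad[z]\le3Y[u_s].$$

Take $e$ from Lemma 6(c). If $|e_1|,|e_2|\ge1/6$, then (9) applies. If some $|e_i|<1/6$, then $|z_i|\le|z|/6+|e^\perp\cdot z|$. This gives $[z]\le6[e^\perp\cdot z]$, so the inequality (9) follows from (8). In both cases,

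$$[E_s]\lesssim(\log n)\,Y^{-\kappa}\big(\mathcal D(z)\,Y\,[u_s]\big)^{1/2}.$$

Since $Y^{1/2-\kappa}\le n^{\kappa-1/2}$, this proves (12).

For each $A$, Lemma 6(c) and telescoping give

$$\sum_s\int\mathcal D(Au_s)=\sum_{j=1}^n\big(\|Au_{2^{-j}}\|_1-\|Au_{n2^{-j}}\|_1\big)\le\log_2n .$$

Also $|\mathcal A|\lesssim\log n$ and $\sum_s\int[u_s]\le n$. Integrate (12), sum over $s$, and apply Cauchy–Schwarz. By (7),

$$\|v\|_1\lesssim1+(\log n)\big(n^\kappa+n^{\kappa-1/2}\,n^{1/2}\log n\big)\lesssim n^\kappa(\log n)^2 .$$

Since $n\asymp\log N$, Theorem 4 is proved. ∎

## References

Statement numbers in [KSW] and [KW] refer to the arXiv versions.

[ASW] R. Ayoush, D. Stolyarov, M. Wojciechowski, *Sobolev martingales*, Rev. Mat. Iberoam. 37 (2021).

[B] J. Boman, *Supremum norm estimates for partial derivatives of functions of several real variables*, Illinois J. Math. 16 (1972).

[CFM] S. Conti, D. Faraco, F. Maggi, *A new approach to counterexamples to $L^1$ estimates: Korn's inequality, geometric rigidity, and regularity for gradients of separately convex functions*, Arch. Ration. Mech. Anal. 175 (2005).

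[FS] G. B. Folland, E. M. Stein, *Hardy Spaces on Homogeneous Groups*, Princeton University Press, 1982.

[KK] B. Kirchheim, J. Kristensen, *On rank one convex functions that are homogeneous of degree one*, Arch. Ration. Mech. Anal. 221 (2016); arXiv:1505.04654.

[KSW] K. Kazaniecki, D. M. Stolyarov, M. Wojciechowski, *Anisotropic Ornstein noninequalities*, Anal. PDE 10 (2017), 351–366; arXiv:1505.05416.

[KW] K. Kazaniecki, M. Wojciechowski, *On Bernstein type quantitative estimates for Ornstein non-inequalities*, arXiv:2206.13666.

[LM] D. V. Limanskii, M. M. Malamud, *Elliptic and weakly coercive systems of operators in Sobolev spaces*, Sb. Math. 199 (2008).

[O] D. Ornstein, *A non-inequality for differential operators in the $L_1$ norm*, Arch. Ration. Mech. Anal. 11 (1962).

[S] D. M. Stolyarov, *Hardy–Littlewood–Sobolev inequality for $p=1$*, Sb. Math. 213 (2022).

[TW] C. P. Tantalakis, M. Wojciechowski, *Finite Riesz products and Ornstein non-inequalities on quantum tori*, arXiv:2604.20774.
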